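\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The M\'ezard--Parisi ansatz for unperturbed diluted spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Gibbs measure of the random $K$-sat model converges in the sense of spin distributions, for every $K\ge2$, every clause density and every positive temperature, with no perturbation of the Hamiltonian. The limit is the one predicted by M\'ezard and Parisi. Its overlaps are ultrametric and satisfy the Ghirlanda--Guerra identities, every multi-overlap is a nonrandom function of the overlaps, and the limit is the unique sign-symmetric minimizer of the M\'ezard--Parisi functional. Analogous results hold for diluted even $p$-spin models with a nonzero external field. For general diluted Ising models, under a nondegeneracy condition and without any convexity, every subsequential limit is a mixture of distributions that satisfy the ansatz. The proof uses the finite trees already present in the random graph in place of a perturbation.
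\end{abstract}

\section{Introduction and main results}

A diluted spin glass is defined by a random Hamiltonian $H_N$ on $\Sigma_N=\{-1,+1\}^N$ in which a typical spin takes part in a bounded number of interactions. Its Gibbs measure and free energy are
\begin{equation}
G_N(\sigma)=\frac{\exp H_N(\sigma)}{Z_N},\qquad F_N=\frac1N\E\log Z_N .
\end{equation}
Draw replicas $\sigma^1,\sigma^2,\ldots$ independently from $G_N$, and write $\mu_N$ for the law of the array $(\sigma_i^l)$ under $\E G_N^{\otimes\infty}$, with $\sigma_i^l=1$ for $i>N$. Let $\M$ be the set of subsequential weak limits of $(\mu_N)$. An element of $\M$ is the law of an \emph{exchangeable} array $(s_i^l)_{i,l\ge1}$, that is, one whose law does not change when the sites $i$ or the replicas $l$ are permuted.

For a finite set $S$ of replicas we write $s_i^S=\prod_{l\in S}s_i^l$, and we put $[n]=\{1,\ldots,n\}$. For any exchangeable array, and any function $\psi$ of finitely many spins of one replica, the limits
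\begin{equation}\label{limits}
R_S=\lim_{m\to\infty}\frac1m\sum_{i\le m}s_i^S,\qquad
\la\psi\ra=\lim_{n\to\infty}\frac1n\sum_{l\le n}\psi(s^l)
\end{equation}
exist almost surely. They are the asymptotic multi-overlaps and Gibbs averages. The overlaps are $R_{l,l'}=R_{\{l,l'\}}$ for $l\ne l'$. Since $\E\prod_i s_i^{S_i}=\E\prod_i R_{S_i}$, the law of the array is determined by the law of its multi-overlaps.

M\'ezard and Parisi \cite{MP} predicted that the states of a diluted model form an ultrametric tree, as in the Sherrington--Kirkpatrick model, and that the magnetizations of different sites are generated along this tree independently. Panchenko \cite{Spins} turned this prediction into a precise conjecture about the elements of $\M$, and named its proof as the final aim of the approach through spin distributions. The formula for the free energy that follows from the prediction was proved recently \cite{OAI,PMP}. For that purpose one may perturb the Hamiltonian and select a convenient subsequence. A small perturbation can change the Gibbs measure completely, so these results do not describe $G_N$ itself.

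In this paper we prove the prediction for $G_N$ itself. For the $K$-sat model we also prove that $\mu_N$ converges, and we identify the limit by a variational principle.

\subsection{Diluted models}

Fix $p\ge2$ and $\alpha>0$. Let $\theta:\{-1,+1\}^p\to\R$ be a random function and let $h$ be a real random variable, possibly equal to zero. Without loss of generality, the law of $\theta$ is invariant under permutations of the arguments. We write $\pi(\lambda)$ for a Poisson variable with mean $\lambda$. The Hamiltonian is
\begin{equation}\label{ham}
H_N(\sigma)=\sum_{k\le\pi(\alpha N)}\theta_k(\sigma_{i_{1,k}},\ldots,\sigma_{i_{p,k}})+\sum_{i\le N}h_i\sigma_i .
\end{equation}
Here $\theta_k$ and $h_i$ are copies of $\theta$ and $h$, the indices are uniform on $[N]$, and all these variables are independent. The terms of the first sum are called clauses. We always assume the following two conditions.
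\begin{itemize}
\item[(A)] With positive probability, the sum
\[
\sum_{x_2,\ldots,x_p=\pm1}\exp\Bigl(\theta(\eps,x_2,\ldots,x_p)+\sum_{j=2}^p h_jx_j\Bigr)
\]
takes different values at $\eps=1$ and $\eps=-1$.
\item[(B)] With positive probability, $\theta$ is not a sum of functions of one variable.
\end{itemize}
Condition (A) says that a dangling clause can produce a field. Condition (B) only excludes independent spins. For convergence we will also use the usual hypothesis of the interpolation method \cite{FL,PT}.
\begin{itemize}
\item[(C)] We have $\E h^2<\infty$, $\E\|\theta\|_\infty^2<\infty$ and
\[
\exp\theta(x_1,\ldots,x_p)=a\bigl(1+b\,\chi_1(x_1)\cdots\chi_p(x_p)\bigr),
\]
where $\chi_1,\ldots,\chi_p$ are i.i.d.\ random functions independent of $b$, $\E|\log a|<\infty$, $|b\chi_1\cdots\chi_p|<1$, and $\E(-b)^n\ge0$ for all $n\ge1$. Moreover, $p$ is even or $\chi_1\ge0$.
\end{itemize}

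\begin{example}[$K$-sat model]\label{exsat}
Let $p=K\ge2$, $\beta>0$, $h=0$ and $\theta(x)=-\beta\prod_{j\le p}(1+J_jx_j)/2$, with independent symmetric signs $J_j$. The sum in (A) equals $2^{p-1}-(1-e^{-\beta})I(\eps=J_1)$. Conditions (A), (B) and (C) hold, with $b=e^{-\beta}-1$ and $\chi_j(x)=(1+J_jx)/2$.
\end{example}

\begin{example}[$p$-spin model in a field]\label{exspin}
Let $\theta(x)=\beta Jx_1\cdots x_p$ with $\beta>0$, and suppose that neither $J$ nor $h$ is almost surely zero. The sum in (A) is proportional to $1+\eps\tanh(\beta J)\prod_j\tanh h_j$, so (A) and (B) hold for every $p$ and every law of $J$. Condition (C) holds, with $b=\tanh(\beta J)$ and $\chi_j(x)=x$, if $p$ is even, $J$ is symmetric, and $J$ and $h$ are square integrable.
\end{example}

\subsection{The M\'ezard--Parisi ansatz}

Let $r\ge0$ and $0<m_1<\cdots<m_r<1$. Let $(w_\gamma)_{\gamma\in\N^r}$ be the weights of the Ruelle probability cascade with these parameters \cite{Ruelle,Book}, and let $g:[0,1]^{r+1}\to[-1,1]$ be measurable. For every site $i$ and every vertex $\gamma$ of the tree $\bigcup_{j\le r}\N^j$, take an independent uniform variable $v_{i,\gamma}$. Sample leaves $\gamma^1,\gamma^2,\ldots$ independently from the weights. Given all this, let the spins $s_i^l$ be independent with means
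\begin{equation}\label{hier}
g\bigl(v_{i,\emptyset},v_{i,\gamma^l|1},\ldots,v_{i,\gamma^l|r}\bigr),
\end{equation}
where $\gamma|j$ consists of the first $j$ coordinates of $\gamma$. We call the law of this array \emph{hierarchical}, and we denote by $\HH$ the weak closure of the set of hierarchical laws. The conjecture in \cite[Section 1.3]{Spins} is that the limiting spin distributions belong to $\HH$. (Our variable $v_{i,\emptyset}$ corresponds to the level with parameter zero in that paper.)

We say that an exchangeable law $\mu$ \emph{satisfies the M\'ezard--Parisi ansatz} if it has the following three properties.
\begin{itemize}
\item[(i)] Almost surely, $R_{2,3}\ge\min(R_{1,2},R_{1,3})$. For $q\ge1$, every bounded measurable function $F$ of $(R_S)_{S\subseteq[q]}$ and every bounded measurable $\psi$, the Ghirlanda--Guerra identities \cite{GG} hold:
\begin{equation}\label{GGintro}
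\E F\psi(R_{1,q+1})=\frac1q\,\E F\,\E\psi(R_{1,2})+\frac1q\sum_{l=2}^q\E F\psi(R_{1,l}).
\end{equation}
\item[(ii)] (Reproducibility.) For each $n\ge1$ there is a nonrandom measurable function $r_n$ such that
\begin{equation}\label{repro}
R_{[n]}=r_n\bigl((R_{l,l'})_{l<l'\le n}\bigr)\quad\text{almost surely.}
\end{equation}
\item[(iii)] $\mu\in\HH$.
\end{itemize}

Our first result needs no convexity, sign symmetry or integrability.

\begin{theorem}\label{T1}
Under (A) and (B), every $\mu\in\M$ is a mixture of laws that satisfy the M\'ezard--Parisi ansatz.
\end{theorem}

The mixing variable is explicit. It is the list of the average magnetizations of the sites with each given finite neighborhood, and we call it the \emph{phase}. One expects the phase to be random at a first-order transition. We will show that under (C) it is never random.

For an exchangeable law $\nu$, define
\begin{equation}\label{P}
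\PP(\nu)=\E\log\Bigl\la\sum_{\eps=\pm1}\exp\bigl(h\eps+A(\eps)\bigr)\Bigr\ra-\E\log\la\exp B\ra ,
\end{equation}
where
\[
A(\eps)=\sum_{k\le\pi(\alpha p)}\theta_k(\eps,s_{1,k},\ldots,s_{p-1,k}),\qquad
B=\sum_{k\le\pi(\alpha(p-1))}\theta_k(s_{1,k},\ldots,s_{p,k}),
\]
and the pairs $(j,k)$ name distinct sites of an array with law $\nu$. On hierarchical laws this is the M\'ezard--Parisi functional.

\begin{theorem}\label{T2}
Under (A), (B) and (C), the sequence $(\mu_N)$ converges. Its limit $\mu$ satisfies the M\'ezard--Parisi ansatz, and
\begin{equation}\label{FE}
\lim_{N\to\infty}F_N=\PP(\mu)=\min_{\nu\in\HH}\PP(\nu).
\end{equation}
\end{theorem}

In particular, the overlap distribution of the $K$-sat model converges at all densities and positive temperatures, and so does the joint law of the Gibbs magnetizations of finitely many sites.

The last result identifies the limit. Call a law \emph{sign-symmetric} if it is invariant under changing the sign of one site in all replicas at once.

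\begin{theorem}\label{T3}
Consider Example \ref{exsat}, or Example \ref{exspin} with $p$ even, $J$ symmetric and $J,h$ square integrable. Under every minimizer of $\PP$ on $\HH$, the family $(R_S)_{|S|\text{ even}}$ has the same law as under $\mu$. If $h$ is symmetric, and in particular in the $K$-sat model, then $\mu$ is the unique sign-symmetric minimizer.
\end{theorem}

Condition (A) fails for the $p$-spin model without a field, and we prove nothing about that model. For even $p$ its global spin-flip symmetry would require a change in the statement of (i).

\subsection{Connections to earlier work}

The upper bound in \eqref{FE} is due to Franz and Leone \cite{FL}; see also \cite{PT}. The invariance equations for spin distributions were obtained in \cite{Spins} with the help of a perturbation of order $o(N)$, and a related description by Bethe states is in \cite{CP}. Panchenko proved that the Ghirlanda--Guerra identities, which a further perturbation enforces, imply ultrametricity \cite{Ultra} and hierarchical exchangeability \cite{HEPS}. With the representation of Austin and Panchenko \cite{AP}, this reduced the ansatz to reproducibility. That property was proved for certain one-step measures in \cite{OneRSB} and, for a modified Hamiltonian, for overlaps with finitely many values in \cite{FiniteRSB}.

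The formula $\lim F_N=\inf_{\HH}\PP$ was proved in 2026 by OpenAI \cite{OAI} for even $p$ and by Panchenko \cite{PMP} for the $K$-sat and even $p$-spin models; see \cite{Potts,Threshold} for extensions. We obtain it again along the way, but it is not new. The result closest to Theorem \ref{T1} is the approximate reproducibility theorem of \cite{PMP}, which allows any overlap distribution. It applies to a Hamiltonian that contains an extensive family of extra clauses of all arities, together with Gaussian and Poisson regularizations. To our knowledge, none of ultrametricity, reproducibility, convergence of $\mu_N$ and uniqueness of the minimizer was known at all temperatures and densities for the unperturbed $K$-sat model. For fully connected models, uniqueness of the Parisi measure is due to Auffinger and Chen \cite{AC}, and Aronow and Lopatto \cite{AL} recently obtained the Ghirlanda--Guerra identities for mixed even $p$-spin models without perturbation.

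Several ideas below come from these and related works. Expanding in the strength of a clause to obtain identities for multi-overlaps is done in \cite{DF}. Testing the invariance equations with specially chosen clauses is the strategy of \cite{FiniteRSB,PMP}, and \cite{PMP} also argues by induction on the number of replicas. Deducing concentration from a smooth upper bound that touches a convex free energy follows \cite{TalPM,Diff}.

Our starting point is that the graph contains order $N$ copies of every finite tree. Attaching one more copy therefore does not change the limit, and this gives one invariance equation for each tree. Analytic continuation extends these equations to trees with arbitrary fields and pair interactions. A suitable choice of tree then gives a single family of identities, Theorem \ref{T4}, indexed by a number $k$ of distinguished replicas. This is done in Section \ref{S2}. In Section \ref{S3}, the case $k=0$ defines the phase, the case $k=1$ gives the Ghirlanda--Guerra identities, and the general case gives reproducibility. In Section \ref{S4} we show that the limit is determined by the local magnetizations, and that under (C) these converge.

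\section{Invariance equations}\label{S2}

\subsection{Trees and properties of convergence}

A \emph{tree} consists of finitely many vertices and clauses. Each clause is an ordered $p$-tuple of distinct vertices, and the incidence graph of vertices and clauses is connected and has no cycles. The vertices are divided into \emph{inner vertices} and \emph{legs}. Each leg belongs to exactly one clause, and one inner vertex is the \emph{root}. A single inner vertex is a tree. In a \emph{labelled tree}, each clause carries a function on $\{-1,+1\}^p$ and each inner vertex carries a real field.

A \emph{type} $\tau$ is a tree together with a set of allowed labels for each clause and each inner vertex. Each set is the whole space or an open box with rational corners, and has positive probability under the law of $\theta$ or $h$. There are countably many types. A \emph{random tree of type $\tau$} has independent labels, distributed as $\theta$ or $h$ conditioned on the allowed sets.

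A \emph{loose copy} of $\tau$ in \eqref{ham} is an injective map of its vertices into $[N]$ and of its clauses into the clauses of $H_N$, which respects the ordered tuples and for which all labels are allowed. It is a \emph{copy} if, in addition, no other clause of $H_N$ contains the image of an inner vertex. Let $n_\tau(i)$ be the number of copies that send the root to $i$. Starting from the root, a copy is fixed by choosing clauses at vertices of known degree. Hence $n_\tau$ is bounded by a constant that depends only on $\tau$.

If $\tau$ has $e$ clauses and $v$ inner vertices, let $\rho_\tau$ be $\alpha^e\exp(-\alpha pv)$ times the product of the probabilities of the allowed sets. For finite $N$ define
\begin{equation}\label{Rtau}
R_S^\tau=\frac1{\rho_\tau N}\sum_{i\le N}n_\tau(i)\,\sigma_i^S,\qquad R_S=\frac1N\sum_{i\le N}\sigma_i^S .
\end{equation}
A \emph{limit system} is a subsequential limit in distribution, under $\E G_N^{\otimes\infty}$, of all the spins together with all the variables \eqref{Rtau}. We denote the limiting spins by $s_i^l$ and keep the other symbols. Every $\mu\in\M$ is the spin distribution of some limit system, and every limit system is invariant under permutations of the replicas.

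Let $\F_q$ be the $\sigma$-algebra generated by the variables \eqref{Rtau} with $S\subseteq[q]$, and let $\F_\infty$ be generated by all of them. These variables do not change when the sites are relabelled, so symmetry among sites gives
\begin{equation}\label{iid}
\E\Bigl[\prod_{i\le m}s_i^{S_i}\Bigm|\F_\infty\Bigr]=\prod_{i\le m}R_{S_i}.
\end{equation}
In particular, $R_S$ agrees with \eqref{limits}. Also, the $L^2$ distance from $n^{-1}\sum_{l\le n}\psi(\sigma^l)$ to the Gibbs average of $\psi$ is $O(n^{-1/2})$ uniformly in $N$. Thus Gibbs averages converge to the averages $\la\psi\ra$ in \eqref{limits}, jointly with all the other variables.

For a labelled tree $T$, let $w_T(\eps,x)$ be its Boltzmann weight when the root has spin $\eps$ and the legs have spins $x$, summed over the spins of the other inner vertices. Put $\psi_T(x)=w_T(1,x)+w_T(-1,x)$. Given a list $\mathbf T=(T_1,\ldots,T_m)$, identify all the legs with distinct sites of a limit system. If $\Phi$ depends on $\F_q$, on Gibbs averages, and on root spins $\eps_j^l$ with $j\le m$ and $l\le q$, define
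\begin{equation}\label{ET}
\E_{\mathbf T}\Phi=\E\,\frac{\sum_{(\eps_j^l)}\Phi\prod_{l\le q}\prod_{j\le m}w_{T_j}(\eps_j^l,s^l)}{\la\prod_{j\le m}\psi_{T_j}\ra^q}.
\end{equation}
This is the expectation in the system with the trees attached. For a function $f$ of $\eps=(\eps_1,\ldots,\eps_m)$, let
\[
\la f\ra_{\mathbf T}=\frac{\la\sum_\eps f(\eps)\prod_j w_{T_j}(\eps_j,\cdot)\ra}{\la\prod_j\psi_{T_j}\ra}.
\]
Exchangeability of the replicas $l>q$ gives $\E_{\mathbf T}\Phi f(\eps^{q+1})=\E_{\mathbf T}\Phi\la f\ra_{\mathbf T}$. In particular, \eqref{ET} does not depend on the choice of $q$.

\begin{lemma}\label{Ltree}
In every limit system, $R_\emptyset^\tau=1$ for all $\tau$. Let $T_1,\ldots,T_m$ be independent random trees of types $\tau_1,\ldots,\tau_m$. For every bounded $\F_q$-measurable $F$ and all $S_1,\ldots,S_m\subseteq[q]$,
\begin{equation}\label{tree}
\E F\prod_{j\le m}R_{S_j}^{\tau_j}=\E\,\E_{\mathbf T}F\prod_{j\le m}\eps_j^{S_j},
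\end{equation}
where the outer expectation on the right is over the labels.
\end{lemma}

\begin{proof}
Both sides are finite signed measures in $F$. So we may assume that $F$ is a continuous function of finitely many of the variables \eqref{Rtau}. Consider the left side for finite $N$, and expand the product as a sum over $m$-tuples of copies. Two copies that share a site have roots at bounded distance, and the expected number of pairs of sites at bounded distance is $O(N)$. Hence the tuples that are not disjoint contribute $O(1/N)$.

Let $v$ be the total number of inner vertices. The clauses form a Poisson process with intensity $\alpha N^{1-p}$ on each tuple of indices. A tree with $e$ clauses has $1+(p-1)e$ vertices, and the probability that no clause meets $v$ given sites tends to $\exp(-\alpha pv)$. So the expected number of disjoint tuples is $(1+o(1))\prod_j(\rho_{\tau_j}N)$. By the Mecke formula, the system seen from such a tuple consists of a Hamiltonian on the other $N-v$ sites with $\pi(\alpha N(1-v/N)^p)$ clauses, and of independent random trees $T_j$ whose legs are attached to distinct sites.

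This Poisson mean is $\alpha(N-v)+O(1)$. We may therefore replace the Hamiltonian on $N-v$ sites by $H_{N-v}$, at a cost $o(1)$ in total variation. Attaching the trees changes $n_\tau(i)$ only at sites within bounded distance of them, and the expected number of these sites is bounded. We may therefore compute the arguments of $F$ in the system $H_{N-v}$. We obtain
\begin{equation}\label{treeN}
\E^{N}F\prod_jR_{S_j}^{\tau_j}=\E\,\E_{\mathbf T}^{N-v}F\prod_j\eps_j^{S_j}+o(1),
\end{equation}
where the superscript gives the number of sites.

Take $F=1$, all $S_j=\emptyset$, and $m=1,2$. This shows that $R_\emptyset^\tau\to1$ in $L^2$. Next take one tree, consisting of a single vertex, and $S_1=\emptyset$. This gives $\E^NF=\E^{N-1}F+o(1)$. Thus shifting a subsequence by a constant does not change the limit of the variables \eqref{Rtau}, and by \eqref{iid} it does not change the limit system. We can now pass to the limit in \eqref{treeN}, first for fixed labels and then by bounded convergence.
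\end{proof}

\begin{remark}
The perturbation in \cite{Spins} was introduced to make $\mu_N$ and $\mu_{N+1}$ have the same limits. The proof shows that the isolated sites already have this effect.
\end{remark}

In a limit system we have $|R_S^\tau|\le R^\tau_\emptyset=1$. Consider the \emph{stars}, that is, the types with one inner vertex and unrestricted labels. If the clauses are numbered, there are $p^d$ stars with $d$ clauses, according to the positions of the root. Give each of them the weight $c_\tau=\rho_\tau/d!=\alpha^de^{-\alpha p}/d!$. These weights add up to one. The sum of $n_\tau(i)/d!$ over all stars is $0$ or $1$ at every site. So, for any finite set of stars, $|R_S-\sum c_\tau R_S^\tau|\le1-\sum c_\tau R_\emptyset^\tau$. In the limit this gives the uniformly convergent series
\begin{equation}\label{stars}
R_S=\sum_{\text{stars }\tau}c_\tau R_S^\tau .
\end{equation}

\subsection{Changing the labels}

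An \emph{extended tree} is defined like a labelled tree, with two specifications. Its clauses carry functions from the support of the law of $\theta$, while its fields are arbitrary real numbers. It may also contain \emph{bonds}, that is, interactions $Jxx'$ with any $J\in\R$ between the spins of two inner vertices. The incidence graph, including the bonds, is still connected and has no cycles. Definition \eqref{ET} applies to extended trees.

\begin{lemma}\label{Lext}
Let $\Lambda(T)$ be a finite linear combination of expressions $\E_TF\eps^S$, with $F$ bounded and $\F_q$-measurable and $S\subseteq[q]$, possibly computed in different limit systems. If $\E\Lambda(T)=0$ for the random tree of every type, then $\Lambda(T)=0$ for every extended tree.
\end{lemma}

\begin{proof}
The quantity $\Lambda(T)$ depends only on $w_T$ up to a constant factor. The denominator $\la\psi_T\ra$ in \eqref{ET} is a convex combination of the finitely many values of $\psi_T$. Hence $\Lambda$ is an analytic function of the values of $w_T$ near any point where $\psi_T>0$. Shrinking the allowed sets to points, we get $\Lambda(T)=0$ when $T$ has no bonds and all its labels lie in the supports of the laws of $\theta$ and $h$.

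\emph{Fields.} By (A), there is a clause with $p-1$ new inner vertices, with all labels in the supports, whose attachment to an inner vertex $u$ has the same effect as adding a field $\eta_0\ne0$ at $u$. Attach $n$ such clauses to $u$. Up to a constant, the weight function becomes $w'+zw''$ with $z=\exp(-2n|\eta_0|)$. Here $w'$ is the part of $w_T$ in which the spin of $u$ has the sign of $\eta_0$, and $w''$ is the rest. The sum of $w'$ over the root spin is strictly positive, so $\Lambda$ is analytic in $z$ in a neighborhood of $[0,\infty)$. It vanishes on a sequence that tends to zero, and hence for all $z>0$. Thus the field at $u$ can be any real number. The attached clauses bring only labels from the supports. We can therefore argue by induction on the number of fields outside the support, and conclude that all fields can be arbitrary.

\emph{Bonds.} By (B), some function in the support of the law of $\theta$ has a nonzero mixed second difference. That is, after $p-2$ of its arguments are suitably fixed, it equals $J_0xx'$ plus an affine function of $(x,x')$, with $J_0\neq0$. We fix these arguments by using new inner vertices whose fields tend to $\pm\infty$, and we cancel the affine part by fields. By continuity, $\Lambda(T)=0$ when all bonds have strength $J_0$.

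Now join $x$ and $x'$ by two such bonds, through a new vertex with field $\eta$. Summing over its spin gives $2\cosh(\eta+J_0(x+x'))$. Up to fields and a constant, this is a bond of strength
\[
J(\eta)=\frac14\log\Bigl(1+\frac{\sinh^2 (2J_0)}{\cosh^2\eta}\Bigr).
\]
These values fill an interval. Since $\Lambda$ is real analytic in the strengths of the bonds, it vanishes for all strengths.
\end{proof}

\subsection{The main identities}

We define \emph{read-once functions} of the spins $\eps_1,\eps_2,\ldots$ recursively. They are the finite products
\begin{equation}\label{ro}
f=\prod_{i\in I}(1+b_i\eps_i)\prod_j(1+z_jf_j),\qquad |b_i|<1,\quad z_j>0,
\end{equation}
in which the $f_j$ are read-once functions and no variable appears twice. Either product may be empty.

Assign a type $\tau_i$ to each variable of $f$. Expand $\prod_{l\in S}f(\eps^l)$ in the monomials $\prod_i\eps_i^{S_i}$, replace each monomial by $\prod_iR_{S_i}^{\tau_i}$, and call the result $K_f(S)$. Since no variable is repeated,
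\begin{equation}\label{Kf}
K_f(S)=\prod_{i\in I}\Bigl(\sum_{A\subseteq S}b_i^{|A|}R_A^{\tau_i}\Bigr)\prod_j\Bigl(\sum_{A\subseteq S}z_j^{|A|}K_{f_j}(A)\Bigr).
\end{equation}
Let $\mathcal X_n$ be the compact space of all families $(R_S^\tau)$ with values in $[-1,1]$, where $\emptyset\ne S\subseteq[n]$. We regard $R_S$ as a continuous function on $\mathcal X_n$ through \eqref{stars}. Let $\A_n$ be the closed linear span in $C(\mathcal X_n)$ of all the functions $K_f([n])$. Each $K\in\A_n$ is symmetric in the replicas, so its value $K(S)$ on any set $S$ of $n$ replicas is well defined. We will use two properties.
\begin{itemize}
\item[(a)] $\A_n$ is an algebra that contains the constants, all $R_{[n]}^\tau$, and $R_{[n]}$.
\item[(b)] If $m\le n$ and $K\in\A_m$, then $\sum_{A\subseteq[n],|A|=m}K(A)$ belongs to $\A_n$.
\end{itemize}
Indeed, $K_fK_{f'}=K_{ff'}$ when $f$ and $f'$ use different variables. The function $R^\tau_{[n]}$ is the coefficient of $b^n$ in the polynomial $K_{1+b\eps}([n])$. For $K=K_f$, the sum in (b) is the coefficient of $z^m$ in $K_{1+zf}([n])$. The coefficients of a polynomial are linear combinations of its values on any interval, and (a) and (b) follow.

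\begin{lemma}\label{Lread}
Let $f$ be a read-once function of the root spins of labelled trees $T_1,\ldots,T_m$ with labels in the supports, and let $z>0$. Then
\begin{equation}\label{reader}
w(\eta,x)=\sum_\eps\bigl(I(\eta=-1)+zf(\eps)I(\eta=1)\bigr)\prod_{j\le m}w_{T_j}(\eps_j,x)
\end{equation}
is a limit of constant multiples of weight functions of extended trees with root spin $\eta$.
\end{lemma}

\begin{proof}
Every strictly positive function of two spins is the weight of a bond and two fields, up to a constant. We construct the factor $I(\eta=-1)+zf(\eps)I(\eta=1)$ by induction on \eqref{ro}. Give the values $\eta=-1$ and $\eta=1$ the weights $1$ and $z$. For $i\in I$, join $\eta$ to $\eps_i$ by the function equal to $1$ if $\eta=-1$ and to $1+b_i\eps_i$ if $\eta=1$. For each $j$, take the structure already constructed for $(z_j,f_j)$, with root $\eta_j$. Join $\eta$ to $\eta_j$ by the function equal to $\delta$ at $(\eta,\eta_j)=(-1,1)$ and to $1$ elsewhere. Sum over the $\eta_j$ and let $\delta\to0$.
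\end{proof}

\begin{theorem}\label{T4}
Consider any limit system. Let $q\ge k\ge0$, $q\ge1$ and $K\in\A_{k+1}$, and write $K_l=K([k]\cup\{l\})$ for $l>k$. Then
\begin{equation}\label{urn}
\E[K_{q+1}\mid\F_q]=\frac kq\,\E[K_{k+1}\mid\F_k]+\frac1q\sum_{l=k+1}^qK_l .
\end{equation}
\end{theorem}

\begin{proof}
It is enough to consider $K=K_f$. Let $F$ be bounded and $\F_q$-measurable, with $\E[F\mid\F_k]=0$. Then $\E FR_S^\tau=0$ for all $\tau$ and all $S\subseteq[k]$. By Lemmas \ref{Ltree} and \ref{Lext}, $\E_TF\eta^S=0$ for every extended tree $T$, where $\eta$ denotes its root spin. Averaging over $S\subseteq[k]$ gives
\[
\E_TF\,I(\eta^1=\cdots=\eta^k=1)=0 .
\]
By continuity this also holds for the weight function \eqref{reader}. After division by $z^k$, it reads
\[
\E_{\mathbf T}\,\frac{F\prod_{l\le k}f(\eps^l)\prod_{l=k+1}^q(1+zf(\eps^l))}{(1+z\la f\ra_{\mathbf T})^q}=0\qquad\text{for all }z>0.
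\]
The derivative at $z=0$ gives
\[
\E_{\mathbf T}\,F\prod_{l\le k}f(\eps^l)\Bigl(\sum_{l=k+1}^qf(\eps^l)-qf(\eps^{q+1})\Bigr)=0.
\]
Now let the $T_j$ be independent random trees of the types assigned to the variables of $f$. Averaging over the labels and applying Lemma \ref{Ltree} with $q+1$ replicas, we get $\E FD=0$, where $D=\sum_{l=k+1}^qK_l-qK_{q+1}$.

Since $F$ was arbitrary, $\E[D\mid\F_q]=\E[D\mid\F_k]$. By exchangeability, the right side equals $-k\,\E[K_{k+1}\mid\F_k]$. This is \eqref{urn}.
\end{proof}

\section{Structure of the limiting distributions}\label{S3}

\subsection{The phase and the Ghirlanda--Guerra identities}

Fix a limit system. With $k=0$ and $q=1$, \eqref{urn} gives $\E[R^\tau_{\{2\}}\mid\F_1]=R^\tau_{\{1\}}$. The two variables $R^\tau_{\{1\}}$ and $R^\tau_{\{2\}}$ have the same second moment, so they are equal almost surely. Thus the \emph{phase}
\[
\omega=\bigl(R^\tau_{\{1\}}\bigr)_\tau,
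\]
which generates $\F_1$, is the same for all replicas.

For the rest of this section we work under the conditional law given $\omega$. For almost every $\omega$, this law is invariant under permutations of the replicas and satisfies \eqref{iid}, and also \eqref{urn} for $k\ge1$. Indeed, each of these properties can be checked on countably many test functions. Under this law $\F_1$ is trivial.

Let $\zeta$ be the law of $R_{1,2}$. Apply \eqref{urn} with $k=1$ to the powers of $R_{1,2}$, and use exchangeability. For each $j\le q$, we find that
\begin{equation}\label{GG}
\text{the law of $R_{j,q+1}$ given $\F_q$ is}\quad\frac1q\Bigl(\zeta+\sum_{l\le q,\,l\ne j}\delta_{R_{j,l}}\Bigr).
\end{equation}
This contains \eqref{GGintro}. With ones on the diagonal, the overlap array is nonnegative definite, and its law is invariant under permutations of the replicas. Panchenko's theorem \cite{Ultra}, together with the Dovbysh--Sudakov representation (see \cite{Book}), states that such an array is almost surely ultrametric if it satisfies the Ghirlanda--Guerra identities. This proves property (i).

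For a level $u$, the relation ``$l=l'$ or $R_{l,l'}\ge u$'' is therefore an equivalence relation. We call its classes \emph{$u$-clusters}. By \eqref{GG}, if $B$ is a $u$-cluster of the first $q$ replicas, then
\begin{equation}\label{join}
\Prob(\text{replica $q+1$ joins $B$}\mid\F_q)=\frac{|B|-\zeta((-\infty,u))}{q}.
\end{equation}

\subsection{Reproducibility}

Fix $k\ge1$ and a type $\tau$. For $l>k$ write
\[
x_l=R^\tau_{[k]\cup\{l\}},\qquad y_l=(R_{1,l},\ldots,R_{k,l}).
\]
Let $C$ be an upper bound for $n_\tau/\rho_\tau$. For finite $N$, $x_l$ is the normalized scalar product of $\sigma^l$ with a vector of norm at most $C$ that does not depend on $l$. Hence, for all finitely supported real coefficients $(a_l)_{l>k}$,
\begin{equation}\label{CS}
\Bigl(\sum_la_lx_l\Bigr)^2\le C^2\Bigl(\sum_la_l^2+\sum_{l\ne l'}a_la_{l'}R_{l,l'}\Bigr).
\end{equation}
This inequality passes to the limit. We first show that, within one sample of replicas, $x_l$ is a continuous function of $y_l$.

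\begin{lemma}\label{Lholder}
Almost surely, $|x_{k+1}-x_{k+2}|\le6C\,\|y_{k+1}-y_{k+2}\|_\infty^{1/2}$.
\end{lemma}

\begin{proof}
Fix $j\le k$ and rational numbers $u<u'$, and put $\eta=2C\sqrt{u'-u}$. Call a replica $l>k$ \emph{admissible} if $R_{j,l}\ge u$ and $R_{i,l}<u'$ for all $i\le k$. We will show that, almost surely,
\begin{equation}\label{adm}
|x_{k+1}-x_{k+2}|\le2\eta\quad\text{if $k+1$ and $k+2$ are admissible.}
\end{equation}
This implies the lemma. Indeed, let $\delta=\|y_{k+1}-y_{k+2}\|_\infty$, and let $j$ maximize $R_{j,k+1}$ over $j\le k$. Both replicas are admissible whenever $u<R_{j,k+1}-\delta$ and $u'>R_{j,k+1}+\delta$. So $|x_{k+1}-x_{k+2}|\le4C\sqrt{2\delta}$.

Let $z=\zeta((-\infty,u'))$ and $z_0=\zeta((-\infty,u))\le z$. If $z=0$ there are no admissible replicas, so assume $z>0$.

\emph{Step 1.} Consider a finite set $I$ of admissible replicas that lie in different $u'$-clusters. By ultrametricity, their mutual overlaps lie in $[u,u')$. Suppose $|I|\ge2M$. In \eqref{CS}, put $a_l=1/M$ on the $M$ replicas of $I$ with the largest values of $x_l$, and $a_l=-1/M$ on the $M$ replicas with the smallest values. The right side is at most
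\[
C^2\bigl(2(u'-u)+2(1-u')/M\bigr),
\]
which is at most $\eta^2$ for a large constant $M=M(u,u')$. So the values $x_l$ of all the other replicas of $I$ are within $\eta$ of each other. Whatever the size of $I$, it therefore contains at most $4M|I|$ ordered pairs with $|x_l-x_{l'}|>\eta$.

\emph{Step 2.} Let $E\in\F_{k+2}$ be the event that $k+1$ and $k+2$ are admissible, lie in different $u'$-clusters, and satisfy $|x_{k+1}-x_{k+2}|>\eta$. Say that $l\le n$ is \emph{alone} in $[n]$ if $\{l\}$ is a $u'$-cluster of the first $n$ replicas. On $E$, both $k+1$ and $k+2$ are alone in $[k+2]$. By \eqref{join}, the probability that $E$ occurs and both are alone in $[n]$ equals
\[
\Prob(E)\prod_{q=k+2}^{n-1}\Bigl(1-\frac{2(1-z)}q\Bigr)\ge c\,\Prob(E)\,n^{2z-2},
\]
with $c>0$ independent of $n$. Similarly, the expected number of replicas that are alone in $[n]$ is
\[
n\prod_{q=1}^{n-1}\Bigl(1-\frac{1-z}q\Bigr)\le n^z .
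\]
Apply Step 1 to the set of admissible replicas that are alone in $[n]$, and take expectations. By exchangeability,
\[
(n-k)(n-k-1)\,c\,\Prob(E)\,n^{2z-2}\le4Mn^z .
\]
Since $z>0$, letting $n\to\infty$ gives $\Prob(E)=0$.

\emph{Step 3.} Suppose that $k+1$ and $k+2$ are admissible. Among the first $k+2$ replicas, the $u$-cluster of $j$ is a union of $u'$-clusters. Their number $d$ is at least two, since $R_{j,k+1}\in[u,u')$. By \eqref{join}, given $\F_{k+2}$, replica $k+3$ joins this $u$-cluster but none of these $u'$-clusters with probability $(dz-z_0)/(k+2)>0$. In that case it is admissible and alone in $[k+3]$. By Step 2 and exchangeability, $x_{k+3}$ is then almost surely within $\eta$ of both $x_{k+1}$ and $x_{k+2}$. The event that \eqref{adm} fails belongs to $\F_{k+2}$, so it must have probability zero.
\end{proof}

It remains to show that this function is not random. The functions in Theorem \ref{T4} are symmetric, so they give direct access only to the list of entries of $y_l$, and not to their order. The next lemma shows that this list is enough if the last replica is chosen well.

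Let $Q=(Q_{l,l'})_{l\ne l'}$ be a symmetric array on a finite set $V$, which is ultrametric in the sense of (i). If $W\subseteq V$ has at least two elements and $m$ is the smallest entry of $Q$ on $W$, then the relation ``$l=l'$ or $Q_{l,l'}>m$'' splits $W$ into at least two \emph{parts}. Start from $V$, and pass repeatedly to a part of smallest cardinality until one element remains. We call an element \emph{light} if it can be reached in this way. A light element always exists.

\begin{lemma}\label{Llight}
Let $Q$ and $Q'$ be ultrametric arrays on $[k+1]$ that agree on $[k]$. Suppose that $k+1$ is light for $Q$, and that the vectors $(Q_{l,k+1})_{l\le k}$ and $(Q'_{l,k+1})_{l\le k}$ are rearrangements of each other. Then $Q=Q'$.
\end{lemma}

\begin{proof}
Let $m$ be the common minimum of the two vectors. By ultrametricity, it is the smallest entry of both arrays. The sets $A=\{l\le k:Q_{l,k+1}>m\}$ and $A'=\{l\le k:Q'_{l,k+1}>m\}$ have the same cardinality. If they are empty, we are done. Otherwise, each of them is a class of the relation ``$l=l'$ or $Q_{l,l'}>m$'' on $[k]$. Since $A\cup\{k+1\}$ is a smallest part of $[k+1]$ for $Q$, every other class has at least $|A|+1$ elements. Hence $A'=A$. Both vectors equal $m$ outside $A$, and $k+1$ is light for the restriction of $Q$ to the smaller set $A\cup\{k+1\}$. We conclude by induction on $k$.
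\end{proof}

Let $\G_k$ be the $\sigma$-algebra generated by the overlaps of the first $k$ replicas.

\begin{lemma}\label{Lrepro}
For all $k\ge1$, $\F_k=\G_k$ up to null sets. In particular, property (ii) holds.
\end{lemma}

\begin{proof}
Both $\sigma$-algebras are trivial for $k=1$. Assume the statement for $k$. By exchangeability, it is enough to show that $x_{k+1}=R^\tau_{[k+1]}$ is $\G_{k+1}$-measurable for each $\tau$.

Let $y_l^*$ be the increasing rearrangement of $y_l$, and let $Y_l=(y_l^*,x_l)$. For $n\ge1$,
\[
\sum_{i\le k}R_{i,k+1}^n=\sum_{i<i'\le k+1}R_{i,i'}^n-\sum_{i<i'\le k}R_{i,i'}^n .
\]
The first sum on the right belongs to $\A_{k+1}$ by (a) and (b), and the second is $\F_k$-measurable. Identity \eqref{urn} is preserved by linear combinations with bounded $\F_k$-measurable coefficients. It therefore holds when $K_l$ is a polynomial in $x_l$ and in the power sums of $y_l$. By the Stone--Weierstrass theorem, it holds when $K_l$ is any continuous function of $Y_l$.

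Take $q=k+1$, and let $\kappa$ be the law of $Y_{k+1}$ given $\F_k$. Then the law of $Y_{k+2}$ given $\F_{k+1}$ is $(k\kappa+\delta_{Y_{k+1}})/(k+1)$. Consequently,
\begin{equation}\label{dom}
\text{the law of $(Y_{k+1},Y_{k+2})$ given $\F_k$ dominates }\ \frac k{k+1}\,\kappa\otimes\kappa .
\end{equation}

Condition on $\F_k$. Call an increasing vector $y^*$ \emph{good} if some rearrangement of it extends the overlap array of $[k]$ to an ultrametric array in which $k+1$ is light. By Lemma \ref{Llight}, a good vector has only one rearrangement $y(y^*)$ that gives an ultrametric extension at all. Hence $y_l=y(y_l^*)$ almost surely whenever $y_l^*$ is good.

Restrict $\kappa$ to good vectors, and let $\kappa'$ be the image of this measure under $(y^*,x)\mapsto(y(y^*),x)$. By \eqref{dom} and Lemma \ref{Lholder},
\[
|x-x'|\le6C\|y-y'\|_\infty^{1/2}
\]
for $\kappa'\otimes\kappa'$-almost all pairs $(y,x)$, $(y',x')$. This is a closed condition, so it holds for all pairs of points in the support of $\kappa'$. The support is therefore the graph of a function of $y$.

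It follows that, on the event that $k+1$ is light, the law of $x_{k+1}$ given $\F_k$ and $y_{k+1}$ is a point mass. Since $\F_k=\G_k$, on this event we have
\[
R^\tau_{[k+1]}=\E\bigl[R^\tau_{[k+1]}\bigm|\G_{k+1}\bigr].
\]
Both $R^\tau_{[k+1]}$ and $\G_{k+1}$ are invariant under permutations of $[k+1]$. So the same equality holds almost surely on the event that $l$ is light, for each $l\le k+1$. One of these events always occurs.
\end{proof}

\subsection{The hierarchical representation}

\begin{proof}[Proof of Theorem \ref{T1}]
The law $\mu$ is the mixture of the conditional laws $\mu_\omega$ of the spins given the phase. They are exchangeable by \eqref{iid}, and we have proved (i) and (ii) for them. It remains to prove (iii).

Partition $\R$ into the intervals $[j2^{-n},(j+1)2^{-n})$, and let $I_0<\cdots<I_r$ be those of positive $\zeta$-measure. Put $m_j=\zeta(I_0\cup\cdots\cup I_{j-1})$, so that $0=m_0<m_1<\cdots<m_r<1$. Define $Q_{l,l'}=j$ if $R_{l,l'}\in I_j$. The array $Q$ is ultrametric. We write $Q|_S$ for its restriction to $S$.

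An ultrametric extension of $Q|_{[q]}$ to $[q+1]$ is specified by the value $j=\max_lQ_{l,q+1}$ and by the cluster $B$ of level $j$ on which this maximum is attained. By \eqref{join}, its probability given $\F_q$ is
\begin{equation}\label{trans}
\frac{|B|-m_r}q\quad\text{if }j=r,\qquad\quad\frac{d\,m_{j+1}-m_j}q\quad\text{if }j<r,
\end{equation}
where $d\ge1$ is the number of clusters of level $j+1$ in $B$. This has three consequences.

First, these numbers are positive, so every finite ultrametric array with entries in $\{0,\ldots,r\}$ occurs with positive probability.

Second, they determine the law of $Q$. Let $\gamma\wedge\gamma'$ be the number of common initial coordinates of two leaves. For leaves sampled from the cascade with parameters $m_1,\ldots,m_r$, the array $(\gamma^l\wedge\gamma^{l'})$ is ultrametric, satisfies the Ghirlanda--Guerra identities, and has $\Prob(\gamma^1\wedge\gamma^2<j)=m_j$; see \cite[Chapter 2]{Book}. So it has the same law as $Q$.

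Third, the probabilities \eqref{trans} depend only on $Q|_{[q]}$. Hence $Q$ is independent of $\F_q$ given $Q|_{[q]}$. By exchangeability,
\begin{equation}\label{rhat}
\E[R_S\mid Q]=\hat r(Q|_S)
\end{equation}
for a function $\hat r$ of finite ultrametric arrays that is invariant under relabelling.

We now define signs $(X_\gamma)$ indexed by $\gamma\in\N^{r+1}$. For distinct $\gamma^1,\ldots,\gamma^q$, let $(X_{\gamma^l})_{l\le q}$ have the law of $(s_1^l)_{l\le q}$ conditioned on $Q_{l,l'}=\gamma^l\wedge\gamma^{l'}$ for all $l<l'\le q$. By \eqref{iid} and \eqref{rhat},
\[
\E\prod_{l\in S}X_{\gamma^l}=\hat r\bigl((\gamma^l\wedge\gamma^{l'})_{l\neq l'\in S}\bigr),\qquad S\subseteq[q].
\]
Thus these laws are consistent, and they define a process whose law is invariant under the bijections of $\N^{r+1}$ that preserve $\wedge$. By the hierarchical de Finetti theorem \cite[Theorem 1]{AP}, such a process has the law of $\bar g(v_\emptyset,v_{\gamma|1},\ldots,v_{\gamma|r+1})$, for some measurable $\bar g$ and independent uniform variables on the vertices of the tree.

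Let $g$ be the integral of $\bar g$ in its last argument, and let $\nu_n$ be the hierarchical law \eqref{hier} defined by $g$ and $m_1,\ldots,m_r$. Under $\nu_n$, given the sampled leaves $\gamma^l\in\N^r$, the sites are independent, and the spins of each site have the law of $(X_{(\gamma^l,l)})_{l\ge1}$. Therefore
\[
\int\prod_is_i^{S_i}\,d\nu_n=\E\prod_i\hat r(Q|_{S_i})=\E\prod_i\E[R_{S_i}\mid Q].
\]
As $n\to\infty$, the $\sigma$-algebras generated by $Q$ increase to the one generated by all the overlaps. By Lemma \ref{Lrepro} and martingale convergence, $\E[R_S\mid Q]\to R_S$. Hence the moments of $\nu_n$ converge to those of $\mu_\omega$, and $\mu_\omega\in\HH$.
\end{proof}

\section{Convergence and uniqueness}\label{S4}

\subsection{Local magnetizations determine the limit}

We no longer condition on the phase.

\begin{lemma}\label{Ldet}
Suppose that $\E R^\tau_{\{1\}}$ takes the same value in two limit systems for every type $\tau$, and that the phase of the first system is nonrandom. Then the two systems have the same spin distribution.
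\end{lemma}

\begin{proof}
By Lemmas \ref{Ltree} and \ref{Lext}, the mean root spin of every extended tree is the same in the two systems. For the weight function \eqref{reader}, the probability that the root spin equals $1$ is
\[
\E_{\mathbf T}\frac{z\la f\ra_{\mathbf T}}{1+z\la f\ra_{\mathbf T}} .
\]
Expanding in $z$, we see that $\E_{\mathbf T}\la f\ra_{\mathbf T}^n=\E_{\mathbf T}\prod_{l\le n}f(\eps^l)$ is the same in the two systems. By Lemma \ref{Ltree}, so is $\E K_f([n])$. Hence so is $\E K$ for every $K\in\A_n$.

Let $\mathcal U_n\subseteq\mathcal X_n$ be the closed set on which the overlaps are ultrametric. Both systems are carried by it. We claim that every symmetric continuous function of the overlaps of $n$ replicas is a uniform limit on $\mathcal U_n$ of elements of $\A_n$. For $n\le2$ this follows from (a). Assume the claim up to some $n\ge2$, and take two points of $\mathcal U_{n+1}$ that $\A_{n+1}$ does not separate. Let $Q$ and $Q'$ be their overlap arrays. By (b), $Q$ and $Q'$ have the same list of $n$-point subarrays, up to relabelling, and the same list of entries. Remove a light element from $Q$. Some element can be removed from $Q'$ so that the two remaining arrays agree after relabelling. The two removed rows are then rearrangements of each other. By Lemma \ref{Llight}, $Q$ and $Q'$ agree up to relabelling. The claim for $n+1$ now follows from the Stone--Weierstrass theorem.

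Since $\A_n$ is an algebra that contains $R_{[n]}$, the claim and exchangeability show that the pair
\[
\bigl((R_{l,l'})_{l<l'\le n},\,R_{[n]}\bigr)
\]
has the same law in the two systems. The first system satisfies \eqref{repro}, so the second satisfies it with the same functions $r_n$. The overlap arrays also have the same law. Thus all the multi-overlaps have the same joint law.
\end{proof}

\subsection{Interpolation and free energy}

From now on we assume (C). Let $\nu\in\HH$. If $\psi_1,\ldots,\psi_m$ are positive functions of disjoint finite sets of spins, then under $\nu$
\begin{equation}\label{add}
\E\log\Bigl\la\prod_{j\le m}\psi_j\Bigr\ra=\sum_{j\le m}\E\log\la\psi_j\ra .
\end{equation}
Indeed, for a hierarchical law these averages are computed by applying the operations $X\mapsto m_j^{-1}\log\E_j\exp(m_jX)$ level by level, where $\E_j$ averages the uniform variables of level $j$; see \cite[Theorem 2.9]{Book}. These operations are additive over independent summands. Both sides of \eqref{add} are continuous in $\nu$, by polynomial approximation of the logarithm, so the identity extends to $\HH$.

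We use the Franz--Leone interpolation in the form given in \cite[Lemma 6]{Spins}. Give the clauses of $H_N$ independent arrival times, uniform on $[0,1]$. Let $\Gamma_t$ be the graph of the clauses that have arrived by time $t$, and let $H_{N,t}$ be \eqref{ham} with only these clauses. Let $A_i^t(\eps)$ and $B^t$ be independent sums like $A(\eps)$ and $B$, with $\pi((1-t)\alpha p)$ and $\pi(t\alpha(p-1)N)$ terms. They all use distinct sites of an independent array with law $\nu$. Fix $\delta\in(0,1)$, and let $W(\sigma)$ be a bounded function that may depend on the fields and on the clauses of $\Gamma_\delta$. Define
\begin{equation}\label{phi}
\varphi_N(t,\lambda)=\frac1N\E\log\Bigl\la\sum_{\sigma\in\Sigma_N}\exp\Bigl(H_{N,t}(\sigma)+\sum_{i\le N}A_i^t(\sigma_i)+B^t+\lambda NW(\sigma)\Bigr)\Bigr\ra .
\end{equation}
Write $\la\cdot\ra_t$ for the corresponding Gibbs average, which acts on $\sigma$ and on the states of $\nu$.

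Suppose that $t>\delta$ or $\lambda=0$. Then the fields and the last term in \eqref{phi} are independent of the Poisson terms being differentiated, and the computation in \cite[Lemma 6]{Spins} applies conditionally on them. It gives
\begin{equation}\label{deriv}
\partial_t\varphi_N(t,\lambda)=-\alpha\sum_{n\ge1}\frac{\E(-b)^n}n\,\E\bigl\la U_n^p-pU_nV_n^{p-1}+(p-1)V_n^p\bigr\ra_t\le0 .
\end{equation}
Here $U_n=N^{-1}\sum_i\E_\chi\prod_{l\le n}\chi_1(\sigma_i^l)$ is a linear combination of multi-overlaps of $\sigma^1,\ldots,\sigma^n$, and $V_n$ is the same combination of the multi-overlaps of the corresponding states of $\nu$. The sign follows from the convexity of $x^p$, on $\R$ if $p$ is even and on $[0,\infty)$ if $\chi_1\ge0$.

By \eqref{add}, $\varphi_N(0,0)$ is the first term of \eqref{P}, and $\varphi_N(1,0)=F_N+\E\log\la\exp B\ra$. Hence
\begin{equation}\label{gap}
\varphi_N(0,0)-\varphi_N(1,0)=\PP(\nu)-F_N\ge0 .
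\end{equation}

\begin{lemma}\label{LFE}
We have $\lim F_N=\min_{\HH}\PP$, and this limit equals $\PP(\mu)$ for some $\mu\in\M$.
\end{lemma}

\begin{proof}
We recall the Aizenman--Sims--Starr bound \cite{ASS}, in the form of \cite[Lemma 4]{Spins}. Consider the system on $N$ sites with $\pi(\alpha(N-p+1))$ clauses. Its law is within $o(1)$ of that of $H_N$ in total variation. Adding $\pi(\alpha(p-1))$ clauses to it gives $H_N$. Adding a site with its field and $\pi(\alpha p)$ clauses gives $H_{N+1}$, up to $O(1/N)$ clauses in expectation. Therefore $\E\log Z_{N+1}-\E\log Z_N\to\PP(\mu)$ along any subsequence on which $\mu_N\to\mu$. Since $F_N$ is the Ces\`aro average of these increments, $\liminf F_N\ge\PP(\mu)$ for some $\mu\in\M$.

By \eqref{limits}, $\PP(\mu)$ is the integral under $\mu$ of a function of the array. So it is the average of $\PP(\mu_\omega)$ over the phase, and $\mu_\omega\in\HH$ by Theorem \ref{T1}. By \eqref{gap}, $\PP\ge\limsup F_N$ on $\HH$. The lemma follows.
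\end{proof}

\subsection{Convergence of local magnetizations}

From now on, $\nu$ is any minimizer of $\PP$ on $\HH$. Then $e_N=\PP(\nu)-F_N\to0$. Let $G_{N,t}$ be the marginal on $\Sigma_N$ of the Gibbs measure in \eqref{phi} with $\lambda=0$, so that $G_{N,1}=G_N$. Under $G_{N,t}$, we define the variables \eqref{Rtau} using the graph $\Gamma_t$.

\begin{lemma}\label{Lmag}
For every type $\tau$, the variable $R^\tau_{\{1\}}$ converges under $\E G_N$ in $L^1$ to a constant. If $t_N\to1$, its mean under $\E G_{N,t_N}$ converges to the same constant.
\end{lemma}

\begin{proof}
We say that a statistic of the graph and of $\sigma$ \emph{converges} if it has both properties in the statement. We prove convergence for three kinds of statistics in turn.

\emph{Step 1: components of $\Gamma_\delta$.} Let $\tau$ be a type without legs. Let $NW(\sigma)$ be the sum of the root spins over all copies of $\tau$ in $\Gamma_\delta$. Each of these copies is a whole component of $\Gamma_\delta$, and one component carries a bounded number of copies. By \eqref{deriv} and \eqref{gap}, for $t\ge\delta$,
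\begin{equation}\label{sandwich}
\varphi_N(t,\lambda)-\varphi_N(t,0)\le\varphi_N(\delta,\lambda)-\varphi_N(\delta,0)+e_N .
\end{equation}

At time $\delta$ the sum over $\sigma$ in \eqref{phi} factors over the components of $\Gamma_\delta$, and different factors use different sites of the array. By \eqref{add}, $N(\varphi_N(\delta,\lambda)-\varphi_N(\delta,0))$ is the expectation of a sum over the components that carry a copy of $\tau$. Each term has a bounded second derivative in $\lambda$. Its first derivative at zero is a sum over the copies. Each copy contributes the mean root spin of its labelled tree, when every vertex is coupled to $\nu$ by $\pi((1-\delta)\alpha p)$ clauses. The average of this quantity over the labels does not depend on $N$, and the expected number of copies divided by $N$ converges. So there are constants $c$ and $L>0$ such that, for fixed $\lambda$ and uniformly in $t\ge\delta$,
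\begin{equation}\label{quad}
\varphi_N(t,\lambda)-\varphi_N(t,0)\le c\lambda+L\lambda^2+o(1).
\end{equation}

By Jensen's inequality, the left side is at least $\lambda$ times the mean of $W$ under $\E G_{N,t}$. Using small $\lambda$ of both signs, we see that this mean tends to $c$.

For $t=1$, the left side of \eqref{quad} is the expectation of $N^{-1}\log\int\exp(\lambda NW)\,dG_N$. Adding one clause or changing one field changes $NW$ by a bounded amount. The Poincar\'e inequality for Poisson processes and the Efron--Stein inequality then show that this random variable has variance $O(1/N)$. Fix $\eta>0$, and apply Markov's inequality with $\lambda=\pm\eta/(2L)$. With probability tending to one,
\[
G_N(|W-c|>\eta)\le2\exp\bigl(-N\eta^2/(8L)\bigr).
\]
Since $W$ is bounded, it converges.

\emph{Step 2: loose copies.} For any type $\tau$, let $NX_\tau$ be the sum of the root spins over all loose copies of $\tau$ in $\Gamma_t$, where $t=1$ or $t=t_N$. For loose copies, a leg is the same as an inner vertex with an unrestricted field. So we may assume that $\tau$ has no legs. Let $e$ be its number of clauses.

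Given $H_{N,t}$ and $\sigma$, the arrival times of the clauses of $\Gamma_t$ are independent and uniform on $[0,t]$. A loose copy that meets $D$ other clauses of $\Gamma_t$ is therefore a copy in $\Gamma_\delta$ with probability $(\delta/t)^e(1-\delta/t)^D$. The expected sum of $D$ over the loose copies is $O(N)$. Hence, for $t\ge\max(\delta,1/2)$,
\[
\E\Bigl|X_\tau-(t/\delta)^e\,\E[W\mid H_{N,t},\sigma]\Bigr|\le L'\delta,
\]
where $L'$ does not depend on $N$ or $\delta$. Let $N\to\infty$, use Step 1, and then let $\delta\to0$. This shows that $X_\tau$ converges.

\emph{Step 3: copies.} Let $\tau$ be any type, with $v$ inner vertices. Now let $D$ count the other clauses that meet an inner vertex of a given loose copy. Then $\rho_\tau NR^\tau_{\{1\}}$ is the sum of the root spins over the loose copies with $D=0$. By the Bonferroni inequalities,
\[
\Bigl|I(D=0)-\sum_{j<n}(-1)^j\binom Dj\Bigr|\le\binom Dn .
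\]
By the Mecke formula, the expected sum of $\binom Dn$ over the loose copies is at most $L''N(\alpha pv)^n/n!$, with $L''$ independent of $n$ and $N$.

The sum over the loose copies of $j!\binom Dj$ times the root spin is a sum over extensions of a loose copy by an ordered list of $j$ other clauses, each meeting an inner vertex. The extensions that contain a cycle or a repeated vertex have expected number $O(1)$. The others are the loose copies of finitely many types. After division by $N$, this sum therefore converges by Step 2. Letting $n\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{Lmag}, all limit systems have the same nonrandom phase. By Lemma \ref{Ldet}, they have the same spin distribution. Thus $\M=\{\mu\}$ and $\mu_N\to\mu$. Since the phase is nonrandom, the mixture in Theorem \ref{T1} is trivial, and $\mu$ satisfies the ansatz. Lemma \ref{LFE} gives \eqref{FE}.
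\end{proof}

\subsection{Uniqueness of the minimizer}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\nu\in\HH$ be a minimizer. By \eqref{deriv} and \eqref{gap}, $\int_0^1|\partial_t\varphi_N(t,0)|\,dt=e_N\to0$. So we can choose $t_N\to1$ such that $\partial_t\varphi_N(t_N,0)\to0$. We compute the limiting law of the even multi-overlaps under $G_{N,t_N}$ in two ways.

First, the proof of Lemma \ref{Ltree} applies to the measures $G_{N,t_N}$, with the same value $t=t_N$ used for $N$ and $N-v$ sites. Indeed, the densities of copies still tend to $\rho_\tau$, since $t_N\to1$. With probability $1-o(1)$, the sums $A_i^t$ at the $v$ inner vertices are empty. The mean number of terms in $B^t$ changes by $O(1)$ when $N$ is replaced by $N-v$, which costs $o(1)$ in total variation. The arguments of Sections \ref{S2} and \ref{S3} and of Lemma \ref{Ldet} use only Lemma \ref{Ltree}, the definitions \eqref{Rtau}, and the symmetries among sites and replicas. So they apply to the limit systems of $G_{N,t_N}$. By Lemmas \ref{Lmag} and \ref{Ldet}, the spin distribution of $G_{N,t_N}$ converges to $\mu$.

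Second, all terms of the series in \eqref{deriv} have the same sign, so each of them tends to zero at $t=t_N$. In the $p$-spin model, $\E(-b)^n>0$ for even $n$ and $U_n=R_{[n]}$. In the $K$-sat model, $\E(-b)^n>0$ for all $n$ and
\[
U_n=2^{-n}\sum_{S\subseteq[n],\ |S|\text{ even}}R_S .
\]
We use the strict convexity of $x^p$ and, in the second case, induction on $|S|$. It follows that, for every set $S$ of even cardinality, the difference between the multi-overlap of $(\sigma^l)_{l\in S}$ and that of the corresponding states of $\nu$ tends to zero in probability under $\E\la\cdot\ra_{t_N}$.

It remains to find the law of the latter multi-overlaps. Given the clauses and fields, the average $\la\cdot\ra_t$ reweights the states of $\nu$ by a positive function $\Psi$ of finitely many spins. Let $\psi$ be any function of finitely many other spins. For small $z$, \eqref{add} gives
\[
\E\log\Bigl(1+z\frac{\la\Psi\psi\ra}{\la\Psi\ra}\Bigr)=\E\log\bigl(1+z\la\psi\ra\bigr).
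\]
Thus $\la\Psi\psi\ra/\la\Psi\ra$ and $\la\psi\ra$ have the same moments. Both are linear in $\psi$, so by polarization the joint moments for several functions $\psi$ agree as well. This means that the array of the unused spins still has law $\nu$ after the reweighting. By \eqref{limits}, the multi-overlaps can be computed from the unused spins, so they keep the law that they have under $\nu$.

Comparing the two computations, the even multi-overlaps have the same joint law under $\nu$ and under $\mu$.

Finally, under a sign-symmetric law, $\E R_S^2=\E s_1^Ss_2^S=0$ for every set $S$ of odd cardinality. Such a law is therefore determined by its even multi-overlaps. If $h$ is symmetric, the law of $H_N$ is invariant under changing the sign of any one spin, so $\mu$ is sign-symmetric. Hence it is the only sign-symmetric minimizer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} M. Aizenman, R. Sims and S. L. Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} \textbf{68} (2003), 214403.

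\bibitem{AL} P. M. Aronow and P. Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442 (2026).

\bibitem{AC} A. Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} \textbf{335} (2015), 1429--1444.

\bibitem{AP} T. Austin and D. Panchenko. A hierarchical version of the de Finetti and Aldous--Hoover representations. \emph{Probab. Theory Related Fields} \textbf{159} (2014), 809--823.

\bibitem{CP} A. Coja-Oghlan and W. Perkins. Spin systems on Bethe lattices. \emph{Comm. Math. Phys.} \textbf{372} (2019), 441--523.

\bibitem{DF} L. De Sanctis and S. Franz. Self-averaging identities for random spin systems. arXiv:0705.2978 (2007).

\bibitem{FL} S. Franz and M. Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} \textbf{111} (2003), 535--564.

\bibitem{GG} S. Ghirlanda and F. Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} \textbf{31} (1998), 9149--9155.

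\bibitem{MP} M. M\'ezard and G. Parisi. The Bethe lattice spin glass revisited. \emph{Eur. Phys. J. B} \textbf{20} (2001), 217--233.

\bibitem{OAI} OpenAI. The M\'ezard--Parisi formula for diluted spin glasses. Preprint, September 23, 2026, github.com/openai/math.

\bibitem{Diff} D. Panchenko. On differentiability of the Parisi formula. \emph{Electron. Commun. Probab.} \textbf{13} (2008), 241--247.

\bibitem{Spins} D. Panchenko. Spin glass models from the point of view of spin distributions. \emph{Ann. Probab.} \textbf{41} (2013), 1315--1361.

\bibitem{Ultra} D. Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} \textbf{177} (2013), 383--393.

\bibitem{Book} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, New York, 2013.

\bibitem{OneRSB} D. Panchenko. Structure of 1-RSB asymptotic Gibbs measures in the diluted $p$-spin models. \emph{J. Stat. Phys.} \textbf{155} (2014), 1--22.

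\bibitem{HEPS} D. Panchenko. Hierarchical exchangeability of pure states in mean field spin glass models. \emph{Probab. Theory Related Fields} \textbf{161} (2015), 619--650.

\bibitem{FiniteRSB} D. Panchenko. Structure of finite-RSB asymptotic Gibbs measures in the diluted spin glass models. \emph{J. Stat. Phys.} \textbf{162} (2016), 1--42.

\bibitem{PMP} D. Panchenko. The M\'ezard--Parisi formula. arXiv:2610.39545 (2026).

\bibitem{Potts} D. Panchenko. The M\'ezard--Parisi formula for diluted Potts models. arXiv:2611.20345 (2026).

\bibitem{Threshold} D. Panchenko. The satisfiability threshold for random $K$-SAT and the zero-temperature M\'ezard--Parisi formula. arXiv:2611.35973 (2026).

\bibitem{PT} D. Panchenko and M. Talagrand. Bounds for diluted mean-fields spin glass models. \emph{Probab. Theory Related Fields} \textbf{130} (2004), 319--336.

\bibitem{Ruelle} D. Ruelle. A mathematical reformulation of Derrida's REM and GREM. \emph{Comm. Math. Phys.} \textbf{108} (1987), 225--239.

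\bibitem{TalPM} M. Talagrand. Parisi measures. \emph{J. Funct. Anal.} \textbf{231} (2006), 269--286.

\end{thebibliography}

\end{document}
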